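\documentclass[english]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
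\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\adj}{adj}

\title{Recognizing affine space in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a finite field or an algebraically closed field of positive characteristic. We prove that, for every sufficiently large $n$, no algorithm decides whether a hypersurface of $\A^{n+1}_k$ is isomorphic to $\A^n_k$. This holds even for hypersurfaces given with an isomorphism between their cylinder and $\A^{n+1}_k$. We deduce that no algorithm recognizes the coordinates of a polynomial ring over $k$, or the linearizable actions of the multiplicative group on affine space.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An affine variety over a field $k$ is an \emph{affine space} if its coordinate ring is a polynomial ring over $k$. An element of a polynomial ring in $n$ variables is a \emph{coordinate} if it belongs to a system of $n$ generators of the algebra. Characterizing the affine spaces among affine varieties, and the coordinates among polynomials, are basic problems of affine algebraic geometry; see the surveys \cite{Kra96,Gup22}.

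The effective version of these problems asks for an algorithm. Over a finite field one can list all candidate isomorphisms, and so an affine space is eventually recognized as such. The question is whether the other varieties can be rejected in finite time. It is the special case of the isomorphism problem for finitely generated commutative rings (see \cite{Poo14}) in which one of the two rings is a fixed polynomial ring.

In this article we answer this question in positive characteristic. Let $p$ be a prime, and let $\F\subseteq k$ be fields such that
\begin{equation}\label{eq:fields}\tag{$*$}
\text{either $\F=k$ is finite of characteristic $p$, or $\F=\F_p$ and $\overline{\F}_p\subseteq k$.}
\end{equation}
The inputs of all algorithms have their coefficients in the finite field $\F$.

\begin{theorem}\label{th:1}
\emph{(Theorem~\ref{th:main})}
There is an integer $n_0$ such that, for every $n\ge n_0$, no algorithm decides whether a given smooth hypersurface $X\subseteq\A^{n+1}_k$ is isomorphic to $\A^n_k$. This remains true if the input includes an isomorphism $X\times\A^1_k\simeq\A^{n+1}_k$.
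\end{theorem}

For $k=\F_p$, this means that one cannot decide whether a finitely presented commutative ring is isomorphic to the fixed ring $\F_p[x_1,\dots,x_n]$.

\begin{theorem}\label{th:2}
\emph{(Corollary~\ref{cor:main})}
For every $n>n_0$, no algorithm decides whether a given polynomial is a coordinate of $k[x_1,\dots,x_n]$, and no algorithm decides whether a given $\Gm$-action on $\A^n_k$ is linearizable.
\end{theorem}

\begin{remark}
The integer $n_0$ is large, and we make no attempt to estimate it. Fields outside \eqref{eq:fields}, such as $\F_p(t)$, are not covered.
\end{remark}

The proof has three steps. We first encode a Diophantine equation by a system of quadratic forms over $k[s_1,s_2]$. We then take the constant family of their common level sets over a line, and twist it at two points of the line which are conjugate over a quadratic extension. A suitable zero of the system allows one to undo the twist, and the twisted family is then a cylinder. If there is no zero, then the twisted family has no $\Ga$-action. Finally, we use this family to parametrize threefolds which become affine spaces after multiplication by a line.

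These steps are related to earlier work as follows.
\begin{itemize}[leftmargin=*]
\item The threefolds are those of Asanuma \cite{Asa87}, who showed that their cylinders are affine spaces. Gupta \cite{Gup14a} proved that they are not affine spaces. In \S~\ref{sec:asanuma} we adapt both arguments to include a parameter.
\item Gupta \cite{Gup14b} showed that a threefold $x^my=F(x,z,t)$ with $m\ge2$ is an affine space if and only if $F(0,z,t)$ is a coordinate of $k[z,t]$. Theorem~\ref{th:1} rules out an effective criterion for general hypersurfaces.
\item The use of elliptic curves for Hilbert's tenth problem over function fields goes back to Denef \cite{Den78}. Kim and Roush \cite{KR92} combined them with conics to treat $\mathbb{C}(t_1,t_2)$, and Eisentr\"ager \cite{Eis12} carried their method to positive characteristic. We need a variant in which the equations are homogeneous and the solutions have no poles.
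\item Our twist is a nonlinear analogue of the non-constant bundles with anisotropic structure group of Parimala \cite{Par78} and Raghunathan \cite{Rag89}. To analyze it we use a substitute, in characteristic $p$, for Jacobian degree inequalities such as those of Shestakov and Umirbaev \cite{SU04}.
\item Kanel-Belov and Chilikov \cite{KBC19} proved that the existence of an embedding of one affine variety in another is undecidable in characteristic zero. Their result does not concern isomorphisms.
\end{itemize}

In \S~\ref{sec:actions} we collect the facts that we need on additive group actions and prove the degree inequality. In \S~\ref{sec:systems} we construct the systems of quadratic forms. The core of the article is \S~\ref{sec:twist}, where the twisted family is defined and studied. Theorems~\ref{th:1} and~\ref{th:2} are proved in \S~\ref{sec:recognition}.

\smallskip
\noindent\textbf{Notation.}
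An \emph{affine domain} is an integral finitely generated algebra over a field. For a multi-index $I$ we write $|I|$ for the sum of its entries. The degree of a rational function in one variable is the degree of its numerator minus that of its denominator, and $\deg 0=-\infty$. The \emph{polar form} of a quadratic form $q$ is $q(y+y')-q(y)-q(y')$. A family of forms is \emph{anisotropic} over a field if it has no nontrivial common zero over that field. Taking leading coefficients shows that this property is preserved by purely transcendental extensions.

\section{Additive group actions}\label{sec:actions}

In this section $K$ is an arbitrary field. We recall the degree function attached to a $\Ga$-action, and we bound the degrees of Taylor coefficients.

\subsection{Generalities}\label{sec:generalities}

Let $B$ be an affine domain over $K$ with a nontrivial $\Ga$-action. Let $B_0$ be the ring of invariants and let $\kappa=\Frac B_0$. There is an element $\lambda\in B$, transcendental over $\kappa$, such that
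\[
B\otimes_{B_0}\kappa=\kappa[\lambda]\qquad\text{and}\qquad B\cap\kappa=B_0;
\]
see \cite[\S~2]{CML05} or \cite[\S~2]{Gup14a}. We write $\deg$ for the degree in $\lambda$ on $\Frac B=\kappa(\lambda)$. An element of $B$ is invariant if and only if its degree is at most $0$. In particular, every factor of a nonzero invariant is invariant.

We will use the following case of the homogenization theorem of Derksen, Hadas and Makar-Limanov.

\begin{lemma}\label{lem:homogenization}
\emph{(\cite{DHML01}; see also \cite[\S~2]{Gup14a})}
Let $P$ be a polynomial ring over $K$ whose variables have integer weights. Let $H\in P$ be a polynomial whose component $\overline H$ of highest weight is irreducible. Assume that $H=\overline H$, or that all the weights are non-negative. Then $P/(\overline H)$ is the graded ring associated with $P/(H)$. Every nontrivial $\Ga$-action on $P/(H)$ induces a nontrivial $\Ga$-action on $P/(\overline H)$ which fixes the leading forms of the invariants.
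\end{lemma}

\subsection{Degrees of Taylor coefficients}

Let $B=K[z_0,\dots,z_n]$ be a polynomial ring with a nontrivial $\Ga$-action. Let $\KK=\Frac B$, and let $\VV=\{f\in\KK\mid\deg f\le0\}$ be the valuation ring of the degree function.

\begin{proposition}\label{prop:taylor}
Let $y_0,\dots,y_n$ generate the field $\KK$ over $K$. Assume that
\[
\det(\partial y_i/\partial z_j)=1,\qquad e:=\deg y_0\ge1,\qquad y_1,\dots,y_n\in\VV.
\]
Let $\zeta$ be a finite set of variables, and let $\sigma\colon\KK\to\KK[[\zeta]]$ be a $K$-algebra homomorphism such that $\sigma(y_0)=y_0$ and $\sigma(y_i)-y_i\in(\zeta)\VV[[\zeta]]$ for $i\ge1$. Then, for every $f\in\VV$, the coefficient of $\zeta^I$ in $\sigma(f)$ has degree at most $2|I|(e-1)$.
\end{proposition}

\begin{proof}
The field $\kappa$ is finitely generated and separable over $K$, since it is a subfield of $\KK$. Let $k_1,\dots,k_n$ be a separating transcendence basis. Both $(dz_0,\dots,dz_n)$ and $(d\lambda,dk_1,\dots,dk_n)$ are bases of the module of differentials of $\kappa[\lambda]$ over $K$. Hence the Jacobian determinant of $z$ with respect to $(\lambda,k_1,\dots,k_n)$ lies in $\kappa^*$, and so does that of $y$.

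By separability, the substitution $\lambda\mapsto\lambda(1+\sx_0)$, $k_i\mapsto k_i+\sx_i$ extends to a $K$-algebra homomorphism $\tau\colon\KK\to\KK[[\sx_0,\dots,\sx_n]]$ which is the identity modulo $(\sx)$ and which maps $\kappa$ into $\kappa[[\sx]]$. If $g\in\kappa[\lambda]$ has degree $d\ge0$, then $\lambda^{-d}\tau(g)$ is a unit of $\VV[[\sx]]$. It follows that $\tau(g)/g\in\VV[[\sx]]$ for all $g\in\KK^*$. In particular $\tau(\VV)\subseteq\VV[[\sx]]$, and the series
\[
\sy_0=\tau(y_0)/y_0-1,\qquad \sy_i=\tau(y_i)-y_i\quad(1\le i\le n)
\]
belong to $(\sx)\VV[[\sx]]$. Write $\sy=A\sx+R(\sx)$, where $R$ has order at least $2$. By the first paragraph, $\Delta=\det A$ belongs to $\kappa^*\lambda/y_0$, so that $\deg\Delta=1-e$.

Put $\sx=\Delta\sx'$ and $\sy=\Delta^2\sy'$. Then
\[
\adj(A)\,\sy'=\sx'+\Delta^{-2}\adj(A)\,R(\Delta\sx'),
\]
and the last term has coefficients in $\VV$ and order at least $2$. Formal inversion expresses $\sx'$ as a power series in $\sy'$ with coefficients in $\VV$. Therefore
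\[
\tau(f)\in\VV[[\Delta^{-2}\sy_0,\dots,\Delta^{-2}\sy_n]]\qquad\text{for all }f\in\VV.
\]
Now $\sigma$ is the composition of $\tau$ with the substitution $\sy_0\mapsto0$, $\sy_i\mapsto\sigma(y_i)-y_i$, because the two maps agree on $y_0,\dots,y_n$. Only monomials of degree at most $|I|$ in $\sy$ contribute to the coefficient of $\zeta^I$, and the bound follows.
\end{proof}

\section{Systems of quadratic forms}\label{sec:systems}

In this section we encode a recursively enumerable set by systems of quadratic forms. The fields $\F\subseteq k$ are as in \eqref{eq:fields}.

\begin{definition}\label{def:system}
A \emph{system of size $(r,N)$} consists of quadratic forms $f_1,\dots,f_r$ and a linear form $\ell$, in $N$ variables and with coefficients in $k[s_1,s_2]$.
\begin{enumerate}[(i),leftmargin=*]
\item It is \emph{split} if there is $x^0\in k[s_1,s_2]^N$ with $f_1(x^0)=\dots=f_r(x^0)=0$ and $\ell(x^0)=1$.
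\item It is \emph{anisotropic} if $(f_1,\dots,f_r)$ is anisotropic over $k(s_1,s_2)$.
\end{enumerate}
\end{definition}

\subsection{Detecting linear dependence on an elliptic curve}

By \cite[Theorems 4.1 and 4.2]{Wat69}, there is an ordinary elliptic curve $E$ over $\F_p$ whose endomorphism ring is the ring of integers $\oo$ of an imaginary quadratic field. As $E$ is ordinary, it acquires no new endomorphisms over extensions of $\F_p$.

Let $\theta_1,\theta_2\colon E^2\to E$ be the projections. A point of $E$ over $k(E^2)$ is a morphism $E^2_k\to E_k$. It is therefore of the form $n_1\theta_1+n_2\theta_2+P_0$, with $n_1,n_2\in\oo$ and $P_0\in E(k)$. We call $(n_1,n_2)$ its \emph{class}.

Fix a prime $l\ne p$. If $k$ is finite, let $\Nm$ be the norm form of the extension of $k$ of degree $l$. Otherwise, let $\Nm(X)=X^l$. Choose $g\in\F(E)$ with a simple zero at every point of $E(\F)$. Let $\CC\subseteq E\times E\times\P$ be the closed subscheme of triples $(P,P',X)$ defined by
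\begin{equation}\label{eq:C}
\sum_{0\le i,j<l}g(P)^i\,g(P')^j\,\Nm(X_{ij})=0 .
\end{equation}
Here the $X_{ij}$ are independent sets of variables, $\P$ is the projective space having all these variables as coordinates, and the equation is homogenized to bidegree $(l-1,l-1)$ in $(g(P),g(P'))\in\P^1\times\P^1$.

\begin{lemma}\label{lem:dependence}
\leavevmode
\begin{enumerate}[(i),leftmargin=*]
\item For every $n\in\oo$, the morphism $E_k\to E^2_k$, $P\mapsto(P,nP)$, lifts to a morphism $E_k\to\CC_k$.
\item If a pair $(\varphi,\varphi')$ of points of $E$ over $k(E^2)$ lifts to a point of $\CC$ over $k(E^2)$, then the classes of $\varphi$ and $\varphi'$ have determinant zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At the generic point of $E$ we have to solve one equation of degree $l$. If $k$ is finite, it has $l^3$ variables and $k(E)$ is a $C_2$ field. Otherwise it has $l^2$ variables and $\overline{\F}_p(E)$ is a $C_1$ field; see \cite{Lan52}. So there is a rational lift, and it is a morphism since $E$ is a smooth curve.

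(ii) If $k$ is infinite, we may replace it by its algebraic closure. Thus $k$ is perfect. Suppose that the determinant is nonzero. Then $(\varphi,\varphi')\colon E^2\to E^2$ is an isogeny followed by a translation. It factors as a purely inseparable isogeny $E^2\to A$ followed by a finite \'etale morphism $A\to E^2$.

There is a $k$-point of $A$ which maps to a pair of simple zeros of $g$. This follows from surjectivity if $k$ is algebraically closed, and the origin is such a point if $k$ is finite. The functions $g(\varphi)$ and $g(\varphi')$ form a regular system of parameters there. So $k(A)$ has a valuation with value group $\Z^2$ and residue field $k$ for which they have values $(1,0)$ and $(0,1)$. Its extension to $k(E^2)$ takes values in $\Gamma=\Z[1/p]^2$, and still has residue field $k$.

The form $\Nm$ is anisotropic over $k$. Hence, if $X_{ij}\ne0$, the corresponding term of \eqref{eq:C} is nonzero and its value is congruent to $(i,j)$ modulo $l\Gamma$. These classes are pairwise distinct, so \eqref{eq:C} has only the trivial solution.
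\end{proof}

\subsection{Encoding a recursively enumerable set}

\begin{proposition}\label{prop:systems}
Let $S\subseteq\N$ be recursively enumerable. There are integers $r,N\ge1$ and a computable sequence $(\Sigma_m)_{m\in\N}$ of systems of size $(r,N)$, defined over $\F$, such that $\Sigma_m$ is split if $m\in S$ and anisotropic if $m\notin S$.
\end{proposition}

\begin{proof}
The set $S$ is Diophantine over $\Z$ by the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat93}, and $\Z$ is Diophantine over $\oo$ by \cite{Den75}. So there is a finite set of equations in unknowns $n_1,\dots,n_u\in\oo$, each of the form
\[
n_i=\gamma\ \ (\text{with }\gamma\in\oo),\qquad n_i+n_j=n_h,\qquad\text{or}\qquad n_in_j=n_h,
\]
which has a solution with $n_1=m$ if and only if $m\in S$.

We define a projective $\F$-scheme $V$, independent of $m$. Start from $E^{2+2u}$, with coordinates $P_1,P_2,A_i,B_i$. To \emph{impose $P\parallel P'$} will mean to add a factor $\P$, with coordinate $X$, and to require $(P,P',X)\in\CC$. For all $i$ we impose
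\begin{equation}\label{eq:copy}
P_1\parallel A_i,\qquad P_2\parallel B_i,\qquad (P_1+P_2)\parallel(A_i+B_i).
\end{equation}
For the three kinds of equations we impose, respectively,
\begin{equation}\label{eq:ring}
A_i=\gamma P_1,\qquad A_i+A_j=A_h,\qquad (P_1+B_i)\parallel(A_j+B_h).
\end{equation}
Let $V_m\to E^2$ be the pull-back of $(P_1,P_2,A_1)\colon V\to E^3$ along $(\theta_1,\theta_2,m\theta_1)$.

If $m\in S$, take a solution and put $A_i=n_i\theta_1$ and $B_i=n_i\theta_2$. Each pair on which $\parallel$ is imposed then has the form $(P,nP)$. By Lemma~\ref{lem:dependence}~(i), the morphism $V_m\to E^2$ has a regular section over $k$.

Conversely, suppose that it has a rational section over $k$, and apply Lemma~\ref{lem:dependence}~(ii). By \eqref{eq:copy}, the classes of $A_i$ and $B_i$ are $(n_i,0)$ and $(0,n_i)$ for some $n_i\in\oo$. By \eqref{eq:ring}, the $n_i$ satisfy the equations. Since $n_1=m$, we get $m\in S$.

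It remains to pass to quadratic forms. Let $R$ be the coordinate ring of $(E\setminus\{0\})^2$ over $k$. A Weierstrass equation makes $R$ a free $k[s_1,s_2]$-module of rank $4$, with a basis defined over $\F_p$ and containing $1$. Use a Segre embedding of $V$ in some $\P^{N_0-1}$. Prescribing a coordinate in $E\subseteq\P^2$ is a linear condition on the Segre coordinates. So the generic fiber of $V_m$ is cut out by computable forms with coefficients in $R$, whose number and degrees do not depend on $m$. After multiplying by monomials, we may assume that they all have the same degree $d$. They are then linear forms on $\mathcal M=(R^{N_0})^{\otimes d}$.

Take as unknown a matrix $Z\in\operatorname{End}_R(\mathcal M)$. Require each column of $Z$ to be annihilated by these linear forms, and to satisfy the linear and quadratic equations of the Veronese cone. Replace the linear equations by their squares. A nonzero solution over $\Frac R$ has a nonzero column, and so gives a rational section of $V_m$. On the other hand, a regular section of $V_m$ gives a direct summand $\mathcal L\subseteq R^{N_0}$ of rank one, and a projector of $\mathcal M$ onto $\mathcal L^{\otimes d}$ is a solution over $R$ with trace $1$.

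Finally, expand the unknowns and the equations in the basis of $R$ over $k[s_1,s_2]$. This gives the forms $f_j$ of $\Sigma_m$. For $\ell$ we take the coefficient of $1$ in the trace of $Z$.
\end{proof}

\section{A twisted family}\label{sec:twist}

In this section $k$ is any field, and $\Sigma=(f_1,\dots,f_r;\ell)$ is a system of size $(r,N)$ with $r\ge1$. We attach to $\Sigma$ a polynomial $\Psi$ which has the first of the following properties if $\Sigma$ is split, and the second one if $\Sigma$ is anisotropic.

\begin{definition}\label{def:rigid}
Let $C$ be a polynomial ring over $k$, and let $\Psi\in C$ be nonzero.
\begin{enumerate}[(i),leftmargin=*]
\item $\Psi$ is \emph{cylindrical} if $C=C'[t]$, where $C'$ is a polynomial ring over $k$ containing $\Psi$ and $t$ is transcendental over $C'$.
\item $\Psi$ is \emph{rigid} if, for every purely transcendental extension $k'$ of $k$, every $\Ga$-action on the $k'$-algebra $C\otimes_kk'$ which fixes $\Psi$ is trivial.
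\end{enumerate}
\end{definition}

\subsection{Setting and first definitions}

Let $a,c,b_0,\dots,b_r$ be new variables. Put
\[
O=k[s_1,s_2,a,c,b_0,\dots,b_r],\qquad K=\Frac O,\qquad L=K(\alpha),\quad\text{where }\alpha^2=\alpha+a.
\]
The extension $L/K$ is Galois of degree $2$ in every characteristic. We denote its conjugation by a bar, so that $\bar\alpha=1-\alpha$.

Let $x$ be a vector of $N$ variables. For $1\le j\le r$, let $w_j=w_j'+\alpha w_j''$, where $w_j'$ and $w_j''$ are variables. We consider the following quadratic forms over $O$:
\[
q_j(x,w_1,\dots,w_r)=f_j(x)+c\,\bigl(\ell(x)^2-w_j\bar w_j\bigr).
\]
Take $r+1$ copies $y_i=(x_i,w_{1i},\dots,w_{ri})$ of these variables, indexed by $0\le i\le r$. Put $y=(y_0,\dots,y_r)$ and
\[
Q_j(y)=\sum_{i=0}^rb_i\,q_j(y_i).
\]
The vector $y$ has $n=(r+1)(N+2r)$ coordinates. Over $L$, we use $w_{ji}$ and $\bar w_{ji}$ as independent coordinates in place of $w'_{ji}$ and $w''_{ji}$.

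\begin{lemma}\label{lem:anisotropic}
If $\Sigma$ is anisotropic, then $(Q_1,\dots,Q_r)$ is anisotropic over $K$.
\end{lemma}

\begin{proof}
This is Springer's leading term argument. Suppose that the $q_j$ have a common zero with entries in $k(s_1,s_2,a)[c]$, not all divisible by $c$. Reducing modulo $c$ shows that $c$ divides $x$. Dividing the equations by $c$ and reducing again gives $w_j\bar w_j\equiv0$, so $c$ divides every $w_j$. This is a contradiction. Thus $(q_j)$ is anisotropic over $k(s_1,s_2,a,c)$.

Now let the entries of $y\neq0$ be polynomials in $b_0,\dots,b_r$ over this field, and fix a monomial order. If $y_i\ne0$ has leading monomial $\mathfrak m_i$, then the vector $(b_iq_j(y_i))_j$ has leading monomial $b_i\mathfrak m_i^2$. These monomials are pairwise distinct, so the sum of these vectors is nonzero.
\end{proof}

Let $t$ be another variable. We put
\[
\eta=\alpha+(1+4a)t,\qquad\delta=\eta\bar\eta,\qquad\nu=r+7,\qquad M=8\nu+8,\qquad\eps=\eta^{2M}.
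\]
The polynomial $\delta=(1+4a)^2t^2+(1+4a)t-a$ is primitive in $O[t]$, and it has two simple roots in $L$. We have $\eps\bar\eps=\delta^{2M}$.

The elements $\eta$ and $\bar\eta$ generate the unit ideal of $O[t][\alpha]$. Indeed, at a common zero we would have $\alpha=\bar\alpha$, hence $1+4a=(\alpha-\bar\alpha)^2=0$, hence $\alpha=\bar\alpha=0$, whereas $\alpha+\bar\alpha=1$. So the coordinates of $\eps$ in the basis $(1,\alpha)$ generate the unit ideal of $O[t]$. We fix an $O[t]$-linear form $\rho$ on $O[t][\alpha]$ with $\rho(\eps)=1$. It can be chosen over the prime field, and depending only on $r$.

\begin{definition}
Let $\Lambda$ be a domain containing $O[t]$. A \emph{shear over $\Lambda$} is an automorphism $\id+\delta^{-8}T$ of $\A^n$ over $\Lambda[\delta^{-1}]$ whose inverse is $\id-\delta^{-8}T$, where $T$ is a polynomial map of degree at most $\nu$ with coefficients in $\Lambda$. Two shears are \emph{close} if their maps $T$ are congruent modulo $\delta^M$.
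\end{definition}

\begin{lemma}\label{lem:close}
If $\Phi$ and $\Phi'$ are close shears over $\Lambda$, then $\Phi'^{-1}\circ\Phi$ is an automorphism of $\A^n$ over $\Lambda$.
\end{lemma}

\begin{proof}
We have $\Phi'^{-1}\circ\Phi=\id+\delta^{-8}(T-T')\circ\Phi$. The last term has coefficients in $\delta^{M-8-8\nu}\Lambda=\Lambda$. The same argument applies to the inverse.
\end{proof}

\subsection{The twist}

For a matrix $\mathbf m=(m_{ji})$, with $1\le j\le r$ and $0\le i\le r$, we put
\[
\chi_i(\mathbf m)=(-1)^i\det\,(b_hm_{jh})_{1\le j\le r,\ h\ne i}\qquad\text{and}\qquad\xi_i(\mathbf m)=m_{1,0}^7\,\chi_i(\mathbf m).
\]
The polynomials $\xi_i$ are homogeneous of degree $\nu$. Expanding a determinant with two equal rows gives
\begin{equation}\label{eq:cross}
\sum_{i=0}^rb_i\,m_{ji}\,\chi_i(\mathbf m)=0\qquad(1\le j\le r).
\end{equation}
Consider the linear form $\mu(w)=-c\,\bigl(\bar\eps w+\eps\bar w-2\delta^{2M}\rho(w)\bigr)$, which is defined over $O[t]$. Let $\Phi$ be the map which fixes every $x_i$ and sends
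\[
w_{ji}\longmapsto w_{ji}+\delta^{-8}\,\xi_i(\mathbf m)\,\eps,\qquad\text{where }\mathbf m=(\mu(w_{jh}))_{j,h}.
\]
Since $\mu(\eps)=0$, the matrix $\mathbf m$ is unchanged by $\Phi$. So $\Phi$ is a shear over $O[t]$. Over $K(t)$ it is unitriangular in suitable linear coordinates, so its Jacobian determinant is $1$.

We now describe $\Phi$ near the two roots of $\delta$. Let $\Lambda_+$ and $\Lambda_-$ be the localizations of $L[t]$ at $(\bar\eta)$ and $(\eta)$. In $\Lambda_+$, the element $\eps$ is a unit and $\bar\eps$ is divisible by $\delta^{2M}$. Thus $\Phi$ is close, over $\Lambda_+$, to the shear $g_+$ which fixes all the $x_i$ and $\bar w_{ji}$, and sends
\[
w_{ji}\longmapsto w_{ji}+\delta^{-8}\,\eps(-c\eps)^\nu\,\xi_i\bigl((\bar w_{jh})_{j,h}\bigr).
\]
Over $\Lambda_-$, it is close to the conjugate shear $g_-$. Since $L[t]=L[t,\delta^{-1}]\cap\Lambda_+\cap\Lambda_-$, Lemma~\ref{lem:close} gives the following criterion.

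\begin{lemma}\label{lem:regular}
Let $F\in L[t,\delta^{-1}][y]$. Then $F\circ\Phi\in L[t][y]$ if and only if $F\circ g_+\in\Lambda_+[y]$ and $F\circ g_-\in\Lambda_-[y]$.
\end{lemma}

From now on, $w_j$ denotes the vector $(w_{j0},\dots,w_{jr})$, and likewise for $\bar w_j$. We write $\langle u,v\rangle=\sum_ib_iu_iv_i$.

\begin{definition}
The \emph{basic functions} are the coordinates of the vectors $x_i$, $w_j-w_1$ and $\bar w_j-\bar w_1$, together with the products $\langle w_j,\bar w_h\rangle$.
\end{definition}

By \eqref{eq:cross}, the basic functions are fixed by $g_+$ and $g_-$. Each $Q_j$ is a polynomial in the basic functions with coefficients in $K$. By Lemma~\ref{lem:regular}, and because $\delta$ is primitive, we have
\[
\psi_j:=Q_j\circ\Phi\in O[t][y].
\]
We put
\begin{equation}\label{eq:Psi}
C=O[t][y]\qquad\text{and}\qquad\Psi=s_1s_2\,a\,c\,b_0\cdots b_r\,\psi_1\cdots\psi_r\in C.
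\end{equation}
The number of variables of $C$ depends only on $(r,N)$. The polynomial $\Psi$ is nonzero. It is computable from $\Sigma$, and it is defined over the same field.

\subsection{Split case}

\begin{proposition}\label{prop:split}
If $\Sigma$ is split, then $\Psi$ is cylindrical.
\end{proposition}

\begin{proof}
Let $x^0$ be as in Definition~\ref{def:system}, and put $y^0=(\delta^Mx^0,\eps,\dots,\eps)$. Since $\eps\bar\eps=\delta^{2M}$, we have $q_j(y^0)=0$ for all $j$. Let $\beta_j$ be the polar form of $q_j$, and define $\Phi'$ by
\[
y_i\longmapsto y_i+\delta^{-8}\,\xi_i(\mathbf m')\,y^0,\qquad\text{where }\mathbf m'=(\beta_j(y^0,y_h))_{j,h}.
\]
This is a shear over $O[t]$, because $\beta_j(y^0,y^0)=2q_j(y^0)=0$. By \eqref{eq:cross},
\[
Q_j\circ\Phi'-Q_j=\delta^{-8}\sum_ib_i\,\xi_i(\mathbf m')\,\beta_j(y^0,y_i)=0.
\]
Modulo $\delta^M$ we have $y^0\equiv(0,\eps,\dots,\eps)$ and $\beta_j(y^0,y_h)\equiv\mu(w_{jh})$. So $\Phi'$ is close to $\Phi$, and $\Theta=\Phi'^{-1}\circ\Phi$ is an automorphism over $O[t]$ by Lemma~\ref{lem:close}. Moreover $\psi_j=Q_j\circ\Theta$. We can therefore take for $C'$ the $O$-algebra generated by the $n$ components of $\Theta$.
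\end{proof}

\subsection{Anisotropic case}

\begin{proposition}\label{prop:rigid}
If $\Sigma$ is anisotropic, then $\Psi$ is rigid.
\end{proposition}

The rest of this subsection is devoted to the proof. The system remains anisotropic over any purely transcendental extension $k'$, so we may assume that $k'=k$. Suppose that a nontrivial $\Ga$-action on $C$ fixes $\Psi$. It then fixes $O$ and all the $\psi_j$.

It is convenient to rename the variables of $C$. We call them $z$ instead of $y$, and we put $y=\Phi(z)$. We thus have a nontrivial action on the $K$-algebra $K[t,z]$ which fixes the elements $Q_j(y)$, and $K[t,\delta^{-1},z]=K[t,\delta^{-1},y]$. Let $\kappa$, $\lambda$ and $\deg$ be as in \S~\ref{sec:generalities}.

\begin{lemma}\label{lem:bounded}
All the coordinates of $y$ have degree at most $0$, and $e:=\deg t\ge1$.
\end{lemma}

\begin{proof}
Expand $y$ in powers of $\lambda^{-1}$. If some coordinate had positive degree, then the leading coefficient of $y$ would be a nontrivial common zero of the $Q_j$ over $\kappa\subseteq K(t,z)$. This contradicts Lemma~\ref{lem:anisotropic}. If $t$ were invariant, then the coordinates of $z=\Phi^{-1}(y)$ would also have degree at most $0$, and the action would be trivial.
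\end{proof}

We extend scalars to $L$. From now on $B=L[t,z]$, and $\kappa$ is the fraction field of its ring of invariants. The basic functions of $y$ belong to $B$ by Lemma~\ref{lem:regular}, and they have degree at most $0$ by Lemma~\ref{lem:bounded}. So they are invariant. Let $\kappa_0\subseteq\kappa$ be the field that they generate over $L$. We regard $g_+$ and $g_-$ as automorphisms of the field $L(t,y)$; they fix $\kappa_0(t)$.

\begin{lemma}\label{lem:quadric}
There are $u_1,u_2,v_1,v_2\in L(y)$, of degree at most $0$, with the following properties.
\begin{enumerate}[(i),leftmargin=*]
\item The coordinates of $y$ are affine functions of $u_1,u_2,v_1,v_2$ over $\kappa_0$.
\item The element $\gamma=u_1v_2-u_2v_1$ lies in $\kappa_0^*$, and this equation generates all the relations between $u_1,u_2,v_1,v_2$ over $\kappa_0(t)$.
\item Writing $u=(u_1,u_2)$ and $v=(v_1,v_2)$, we have
\[
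g_+(u,v)=\bigl(u+\delta^{-8}c_+h_+(v)\,v,\ v\bigr),\qquad g_-(u,v)=\bigl(u,\ v+\delta^{-8}c_-h_-(u)\,u\bigr),
\]
where $c_\pm$ is a unit of $\Lambda_\pm$ and $h_\pm$ is a polynomial of degree exactly $7$ over $\kappa_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $2\le j\le r$, put $d_j=w_j-w_1$ and $\bar d_j=\bar w_j-\bar w_1$. These are vectors of $\kappa_0^{r+1}$. The coordinates of $w_1,d_2,\dots,d_r,\bar w_1,\bar d_2,\dots,\bar d_r$ are algebraically independent over $L$. In particular, the matrices $(\langle d_j,\bar d_h\rangle)$ and $(\langle w_j,\bar w_h\rangle)$ are invertible. Let $\Pi\subseteq\kappa_0^{r+1}$ be the orthogonal of the $\bar d_j$, and let $\bar\Pi$ be the orthogonal of the $d_j$. These are two planes in perfect duality.

Write $w_1=w^\circ+u$, where $w^\circ$ is a linear combination of the $d_j$ and $u\in\Pi\otimes L(y)$. Write $\bar w_1=\bar w^\circ+v$ in the same way. The products $\langle w_1,\bar d_j\rangle$ and $\langle d_j,\bar w_1\rangle$ lie in $\kappa_0$, so $w^\circ$ and $\bar w^\circ$ lie in $\kappa_0^{r+1}$. This gives (i), and the bound on the degrees, for any bases of $\Pi$ and $\bar\Pi$. The element $\gamma=\langle u,v\rangle$ is the quotient of the determinants of the two matrices above, so it lies in $\kappa_0^*$.

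For $v'\in\bar\Pi$, let $Jv'$ be the value of $(\chi_0,\dots,\chi_r)$ on the matrix with rows $v',\bar d_2,\dots,\bar d_r$. The map $J$ is linear and injective. By \eqref{eq:cross}, it takes values in $\Pi$ and satisfies $\langle Jv',v'\rangle=0$. We can therefore choose bases of $\Pi$ and $\bar\Pi$ in which $J$ is the identity matrix and $\langle u,v\rangle=u_1v_2-u_2v_1$. The analogous isomorphism $\bar J\colon\Pi\to\bar\Pi$ satisfies $\langle u',\bar Ju'\rangle=0$ for all $u'$, so its matrix is scalar.

By row operations, the value of $(\chi_i)$ on the matrix with rows $\bar w_1,\dots,\bar w_r$ is $Jv$. The coordinate $\bar w_{1,0}$ is an affine function of $v$. It is not constant, since $(1,0,\dots,0)$ is not in the span of the $d_j$. This gives (iii) for $g_+$, with $h_+=\bar w_{1,0}^7$. The case of $g_-$ is the same.

Finally, $\kappa_0$ is generated over $L$ by the coordinates of the $x_i$, $d_j$ and $\bar d_j$, by the $2(r-1)$ coefficients of $w^\circ$ and $\bar w^\circ$, and by $\gamma$. These are $n-3$ elements. So $L(y)$ has transcendence degree at least $3$ over $\kappa_0$. Since $t$ is transcendental over $L(y)$, this proves (ii).
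\end{proof}

The transcendence degrees of $\kappa$ and $\kappa_0(t)$ over $L$ are $n$ and $n-2$. So there is an invariant $F\in B$ which does not belong to $\kappa_0(t)$. Write $F$ as a polynomial in $u_1,u_2,v_1,v_2$ over $\kappa_0[t,\delta^{-1}]$, of least possible degree $D$. Then $D\ge1$. Let $d$ be the degree of $F$ as a rational function of $t$ over $L(y)$.

The next two lemmas contradict each other, which proves Proposition~\ref{prop:rigid}. The first one uses only that $F$ belongs to $B$, and the second one uses its invariance.

\begin{lemma}
We have $d\ge4D$.
\end{lemma}

\begin{proof}
Put $\omega=v_2/v_1$. Then $v_2=\omega v_1$ and $u_2=\omega u_1-\gamma/v_1$, and $\omega,u_1,v_1$ are algebraically independent over $\kappa_0(t)$. We have
\[
F=\sum F_{ij}(t,\omega)\,u_1^iv_1^j,\qquad F_{ij}\in\kappa_0[t,\delta^{-1},\omega],
\]
where the sum is over $i\ge0$ and $j\ge-D$ with $i+j\le D$. The integer $d$ is the largest degree in $t$ of the $F_{ij}$. Put $F_i=F_{i,D-i}$. If $F^{\mathrm{top}}$ is the part of degree $D$ of the polynomial which represents $F$, then
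\begin{equation}\label{eq:top}
F^{\mathrm{top}}(X,\omega X,Y,\omega Y)=\sum_{i=0}^DF_i(t,\omega)X^iY^{D-i}.
\end{equation}
As $D$ is minimal, $F^{\mathrm{top}}$ is not divisible by $u_1v_2-u_2v_1$. So some $F_i$ is nonzero.

Let $R_+$ be the localization of $\kappa_0(\omega)[t]$ at $(\bar\eta)$, and let $\ord_+$ be its valuation; $\delta$ is a uniformizer. The automorphism $g_+$ fixes $\omega$ and $v_1$, and sends $u_1$ to $u_1+\delta^{-8}\pi(v_1)$, where $\pi\in R_+[v_1]$ has degree $8$ and its leading coefficient is a unit.

Put $U=\delta^8u_1$, and write $v_1^DF=G(U,v_1)$. The polynomial $G$ has coefficients in $\Frac R_+$ and degree at most $2D$ in $v_1$. Euclidean division with respect to $v_1$ gives
\[
G=\sum_{0\le h\le D/4}G_h(U,v_1)\,\bigl(U-\pi(v_1)\bigr)^h,\qquad\deg_{v_1}G_h\le7.
\]
Applying $g_+$, we obtain
\[
v_1^D\,(F\circ g_+)=\sum_h\delta^{8h}\,G_h\bigl(\pi(v_1)+\delta^8u_1,\,v_1\bigr)\,u_1^h.
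\]
By Lemma~\ref{lem:regular}, the left-hand side has coefficients in $R_+$. The polynomials $(\pi(v_1)+\delta^8u_1)^iv_1^ju_1^h$ with $0\le j\le7$ are linearly independent modulo $\delta$, since their reductions have the distinct leading monomials $v_1^{8i+j}u_1^h$. It follows that each $\delta^{8h}G_h$ has coefficients in $R_+$, and hence so does $\delta^{2D}G$. The coefficients of $G$ are the $\delta^{-8i}F_{ij}$. Therefore
\[
\ord_+F_i\ge8i-2D.
\]

We now exchange the roles of $u$ and $v$, using $u_2/u_1$ in place of $\omega$ and $g_-$ in place of $g_+$. By \eqref{eq:top}, the coefficients of total degree $D$ are the same polynomials $F_i$. So the order of $F_i$ at $(\eta)$ satisfies
\[
\ord_-F_i\ge8(D-i)-2D.
\]
A nonzero $F_i$ has no other finite pole in $t$. Its degree in $t$ is thus at least $\ord_+F_i+\ord_-F_i\ge4D$.
\end{proof}

\begin{lemma}
We have $d<4D$.
\end{lemma}

\begin{proof}
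Since $\deg\gamma=0$, one of $u_1,u_2,v_1,v_2$ has degree exactly $0$. The argument is the same in the four cases, so we assume that $\deg v_1=0$. Eliminating $u_2=(u_1v_2-\gamma)/v_1$, we get
\[
v_1^DF=\sum_{|I|\le2D}a_I\,u_1^{I_1}v_1^{I_2}v_2^{I_3},\qquad a_I\in\kappa_0(t).
\]
This element has degree $0$, because $F$ is invariant. The largest degree in $t$ of the $a_I$ is $d$. Moreover $\deg a_I=e\deg_ta_I$, because $\kappa_0\subseteq\kappa$.

Let $\sigma\colon L(t,y)\to L(t,y)[[\zeta_1,\zeta_2,\zeta_3]]$ be the $\kappa_0(t)$-algebra homomorphism which sends $(u_1,v_1,v_2)$ to $(u_1+\zeta_1,v_1+\zeta_2,v_2+\zeta_3)$. The coordinates of $y$ belong to $\kappa_0[u_1,v_1^{\pm1},v_2]$, and all the elements of this ring have degree at most $0$. The Jacobian determinant of $(t,y)$ with respect to $(t,z)$ is $1$. So Proposition~\ref{prop:taylor} applies to $\sigma$, with $t$ as the distinguished generator.

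Among the multi-indices with $\deg_ta_I=d$, choose one with $|I|$ maximal. The coefficient of $\zeta^I$ in $\sigma(v_1^DF)$ is the sum of $a_I$ and of terms of degree at most $e(d-1)$. So it has degree $ed$, and Proposition~\ref{prop:taylor} gives
\[
ed\le2|I|(e-1)\le4D(e-1)<4De.\qedhere
\]
\end{proof}

\section{Recognition of affine space}\label{sec:recognition}

In this section $k$ has characteristic $p>0$. We attach to a polynomial $\Psi$ a hypersurface which is an affine space if $\Psi$ is cylindrical, and is not one if $\Psi$ is rigid. We then prove the results stated in the introduction.

\subsection{Asanuma threefolds with a parameter}\label{sec:asanuma}

Let $C$ be a polynomial ring over $k$, and let $\Psi\in C$ be nonzero. We put
\[
G=Z^p+\Psi^pW^{p+1},\qquad H=X^2Y-W-G^p,\qquad A(C,\Psi)=C[X,Y,Z,W]/(H).
\]
The polynomial $H$ is irreducible, and it defines a smooth hypersurface since $\partial H/\partial W=-1$.

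\begin{lemma}\label{lem:stable}
The ring $A(C,\Psi)[V]$, where $V$ is a new variable, is a polynomial ring in four variables over $C$. Such variables are given by explicit formulas.
\end{lemma}

\begin{proof}
Put $h=Z+\Psi G^{p+1}$. Modulo $W+G^p$ we have $G\equiv h^p$, and so $W\equiv-h^{p^2}$ and $Z\equiv h-\Psi h^{p(p+1)}$. Conversely, the substitution $Z=T-\Psi T^{p(p+1)}$, $W=-T^{p^2}$ gives $G=T^p$, $W+G^p=0$ and $h=T$. So we have the following equality of ideals of $C[Z,W,T]$:
\[
\bigl(W+G^p,\ T-h\bigr)=\bigl(Z-T+\Psi T^{p(p+1)},\ W+T^{p^2}\bigr).
\]
Put $T=h+X^2V$. Then $A(C,\Psi)[V]$ is obtained from $C[X,Z,W,T]$ by adjoining the quotients by $X^2$ of the elements of this ideal. It is therefore generated over $C$ by
\[
X,\qquad T,\qquad\frac{Z-T+\Psi T^{p(p+1)}}{X^2},\qquad\frac{W+T^{p^2}}{X^2}.
\]
These four elements are algebraically independent over $C$ for dimension reasons.
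\end{proof}

\begin{proposition}\label{prop:asanuma}
\leavevmode
\begin{enumerate}[(i),leftmargin=*]
\item If $\Psi$ is cylindrical, then $A(C,\Psi)$ is a polynomial ring over $k$.
\item If $\Psi$ is rigid, then $A(C,\Psi)$ is not a polynomial ring over $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) With the notation of Definition~\ref{def:rigid}, we have $A(C,\Psi)=A(C',\Psi)[t]$. This is a polynomial ring over $C'$ by Lemma~\ref{lem:stable}.

(ii) Suppose that $A=A(C,\Psi)$ is a polynomial ring. Grade $A$ by giving weight $-1$ to $X$, weight $2$ to $Y$, and weight $0$ to $Z$, $W$ and $C$. Since $Y$ has positive weight, one of the variables of the polynomial ring $A$ has a leading form of positive weight. This leading form is divisible by $Y$. Translating another variable gives a nontrivial $\Ga$-action which fixes the first one. By Lemma~\ref{lem:homogenization}, there is a nontrivial action on $A$ which fixes its leading form, and hence fixes $Y$.

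Now give $X,Y,Z,W$ the weights $0,\ p^2(p+1),\ p+1,\ p$, and give $C$ the weight $0$. By Lemma~\ref{lem:homogenization} again, there is a nontrivial action fixing $Y$ on
\[
B=C[X,Y,Z,W]/(X^2Y-G^p).
\]
Let $\kappa[\lambda]$ be the corresponding localization of $B$. The equation of $B$ lies in $(X,G)^2$, so $B$ is not regular at any prime ideal containing $X$ and $G$. As $\kappa[\lambda]$ is regular, $X$ and $G$ generate its unit ideal. Since $X^2Y=G^p$ and $Y\in\kappa^*$, both $X$ and $G$ are units of $\kappa[\lambda]$. So they are invariant.

The field $\Frac B=(\Frac C)(X,Z,W)$ is purely transcendental over $k$, and in its module of differentials we have $dG=\Psi^pW^p\,dW\ne0$. So there is a $k$-derivation $\partial$ of $\kappa$ with $\partial G\ne0$. Extend it to $\kappa[\lambda]$ by $\partial\lambda=0$. Then
\[
\Psi^pW^p\,\partial W=\partial G\in\kappa^*.
\]
It follows that $\Psi$ and $W$ are units of $\kappa[\lambda]$, and so they are invariant. Then $Z^p=G-\Psi^pW^{p+1}$ is invariant, and so is $Z$.

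Inverting the nonzero elements of $k[X,Z,W]$, we obtain a nontrivial action on the $k(X,Z,W)$-algebra $C\otimes_kk(X,Z,W)$ which fixes $\Psi$. So $\Psi$ is not rigid.
\end{proof}

\subsection{Undecidability}

Let $\F\subseteq k$ be as in \eqref{eq:fields}. The next result, applied to a set $S$ which is recursively enumerable but not recursive, gives Theorem~\ref{th:1}.

\begin{theorem}\label{th:main}
Let $S\subseteq\N$ be recursively enumerable. There is an integer $n_0$ such that, for every $n\ge n_0$, there is a computable sequence of smooth hypersurfaces $X_m\subseteq\A^{n+1}_\F$ and of isomorphisms $X_m\times\A^1_\F\simeq\A^{n+1}_\F$ satisfying
\[
(X_m)_k\simeq\A^n_k\quad\Longleftrightarrow\quad m\in S.
\]
\end{theorem}

\begin{proof}
Let $\Sigma_m$ be the systems of Proposition~\ref{prop:systems}, and let $\Psi_m\in C$ be the corresponding polynomials \eqref{eq:Psi}. They are computable and defined over $\F$, and $C$ does not depend on $m$. By Propositions~\ref{prop:split} and~\ref{prop:rigid}, the polynomial $\Psi_m$ is cylindrical if $m\in S$ and rigid if $m\notin S$.

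Put $n_0=\dim C+3$. For $n>n_0$, adjoin $n-n_0$ variables to $C$ and multiply $\Psi_m$ by their product. This preserves cylindricity. It also preserves rigidity, because an action which fixes the product fixes the new variables, and these can be moved into the field $k'$.

Let $X_m$ be the hypersurface $H=0$ attached to $\Psi_m$ in \S~\ref{sec:asanuma}. The result now follows from Lemma~\ref{lem:stable} and Proposition~\ref{prop:asanuma}.
\end{proof}

\begin{corollary}\label{cor:main}
Let $n_0$ be as in Theorem~\ref{th:main} for a set $S$ which is not recursive, and let $n\ge n_0$. Then no algorithm decides
\begin{enumerate}[(i),leftmargin=*]
\item whether a given element of $\F[x_0,\dots,x_n]$ is a coordinate of $k[x_0,\dots,x_n]$;
\item whether a given $\Gm$-action on $\A^{n+1}_\F$ is linearizable over $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Identify $X_m\times\A^1$ with $\A^{n+1}$. The projection to $\A^1$ becomes a computable polynomial $V_m$ with zero scheme $X_m$. The action of $\Gm$ on $\A^1$ by scaling becomes a computable action on $\A^{n+1}$ with fixed scheme $X_m$.

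If $(X_m)_k\simeq\A^n_k$, then $V_m$ is a coordinate and the action is linearizable. Conversely, the zero scheme of a coordinate and the fixed scheme of a linearizable action are affine spaces. So each of the two properties is equivalent to $m\in S$.
\end{proof}

\end{document}
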